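\documentclass[12pt,a4paper,oneside,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{typearea}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\title[Growth and comparison in arbitrary dimension]{Subexponential Growth and Comparison for \'Etale Groupoids of Arbitrary Dimension}
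\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{\'Etale groupoids, dynamical comparison, subexponential growth, elementary amenable groups, type semigroup}
\subjclass[2020]{Primary: 22A22; Secondary: 37B05, 43A07}

\begin{document}

\begin{abstract}
We show that a Hausdorff \'etale groupoid with compact unit space has comparison whenever it has subexponential growth and is covered by compact open bisections. Neither minimality nor a bound on the dimension is needed, and the covering hypothesis cannot be removed. A relative version of this result gives comparison for every action of an elementary amenable group, or more generally a subexponentially amenable group, on any compact Hausdorff space. The method also shows that the type semigroup of every amenable ample groupoid with compact unit space is almost unperforated.
\end{abstract}

\maketitle

\section{Introduction}

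Among finitely generated groups, bounded doubling is a very rigid condition. By Gromov's theorem \cite{Gro81} it holds only for virtually nilpotent groups. Subexponential growth leaves much more room, as Grigorchuk's examples show \cite{Gri84}, and many of the most familiar amenable groups, such as the lamplighter group, grow exponentially. When a dynamical theorem is proved under a doubling hypothesis, one therefore wants to know how far up this scale it remains true.

This article addresses the question for dynamical comparison. Let $G$ be an \'etale groupoid with compact unit space $X$. A closed set $A\subseteq X$ is subequivalent to an open set $B\subseteq X$, written $A\precsim B$, if $A$ has a finite open cover whose members can be moved by $G$ to disjoint subsets of $B$. Comparison asks that this be possible whenever every invariant probability measure gives less mass to $A$ than to $B$. Weak $m$-comparison asks only for an embedding into $m+1$ copies of $B$, and only under a uniform gap between the masses (Definition~\ref{def:comparison}).

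Austad and B\"onicke \cite[Theorem~4.8]{AB26}, extending a theorem of Naryshkin on groups of polynomial growth \cite{Nar22}, proved that $G$ has weak $m$-comparison for some $m$ if $X$ is metrizable and $G$ carries a comparison admissible length function with uniformly bounded doubling. Their $m$ depends on the doubling and admissibility constants. Our first result replaces doubling by subexponential growth and gives the strongest conclusion, comparison itself.

\begin{introtheorem}[cf.\ Theorem~\ref{thm:subexp}]\label{intro:A}
Let $G$ be a locally compact Hausdorff \'etale groupoid with compact unit space. If $G$ is covered by compact open bisections and has locally subexponential growth, then $G$ has comparison.
\end{introtheorem}

Both hypotheses follow from those of \cite{AB26}. The covering hypothesis holds for all transformation groupoids and puts no restriction on the space $X$. It cannot be omitted: Example~\ref{ex:sharp} is a groupoid with orbits of size at most three which fails weak $m$-comparison for every $m$.

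In dimension zero, comparison is now well understood. Downarowicz and Zhang \cite{DZ23} proved it for actions of groups of locally subexponential growth, and Glasner and Liu \cite{GL26} for actions of all countable amenable groups. Liu, Ma and Wu \cite{LMW26} treated ample groupoids that are fibrewise supramenable, or minimal and amenable; the principal case of the latter result is also due to Elek and Tim\'ar \cite{ET26}. For free actions such results extend to finite-dimensional spaces by work of Kerr and Szab\'o \cite{KS20}, a setting in which Kerr and Naryshkin \cite{KN21} had earlier treated elementary amenable groups.

All of these arguments rest on clopen partitions. On general spaces, comparison for amenable groups has to our knowledge required either polynomial growth or additional Rokhlin-type hypotheses on the action, as in \cite{Nar24}. Infinite dimension does make a difference: Keuppens and Mart\'inez \cite{KM26} constructed a minimal amenable groupoid without comparison.

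To reach groups of exponential growth, we work with a topological form of Hall's marriage theorem. We say that $G$ has the \emph{Hall property} if $A\precsim B$ holds whenever $A$ and $B$ satisfy Hall's condition along the source fibres with a ratio greater than one (Definition~\ref{def:hall}). This is what the proof of Theorem~\ref{intro:A} establishes, and it passes from a subgroupoid to a larger groupoid as long as the number of cosets grows slowly.

\begin{introtheorem}[cf.\ Theorem~\ref{thm:relative}]\label{intro:B}
Let $G$ be a topologically amenable locally compact Hausdorff \'etale groupoid with compact unit space, covered by compact open bisections. Let $H$ be a clopen subgroupoid containing the units, relative to which $G$ has locally subexponential growth. If $H$ has the Hall property, then so does $G$.
\end{introtheorem}

The \emph{subexponentially amenable} groups form the smallest class that contains the finitely generated groups of subexponential growth and is closed under subgroups, quotients, extensions and directed unions. It includes all solvable groups, and more generally all elementary amenable groups.

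\begin{introcorollary}[cf.\ Corollaries~\ref{cor:actions} and \ref{cor:af}]\label{intro:C}
Every action of a subexponentially amenable group on a compact Hausdorff space has comparison. Consequently, a free action of a countably infinite subexponentially amenable group on a compact metrizable space is almost finite if and only if it has the small boundary property.
\end{introcorollary}

The main step in the proof of Theorem~\ref{intro:B} also gives new information in dimension zero. Glasner and Liu leave open whether their almost unperforation theorem holds without minimality \cite[Section~1]{GL26}, and minimality is likewise assumed in the corresponding results for amenable groupoids in \cite{LMW26,ET26}. Using the three-to-two theorem of \cite{GL26,LMW26}, we remove this assumption.

\begin{introtheorem}[cf.\ Theorem~\ref{thm:ample}]\label{intro:D}
The type semigroup of every topologically amenable Hausdorff ample groupoid with compact unit space is almost unperforated.
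\end{introtheorem}

We do not settle whether Corollary~\ref{intro:C} holds for all amenable groups; see \cite[Problem~XXXIII]{STW25} and \cite[Question~6.2.3]{Gar26}. Proposition~\ref{prop:absorb} reduces this question to proving the Hall property for a single ratio, which may be as large as one likes.

Our substitute for clopen partitions is an auction in the spirit of \cite{DGS86}. The points of $A$ bid for the points of $B$, and the bids depend continuously on a price function. As in Perron's method in potential theory, we take the infimum of all price functions that produce a matching. The bids are arranged so that each bidder raises only one of them at a time, which lets us count ties without any control on the dimension. The counting is a version of the expansion of alternating paths used in \cite{LN11,DZ23}. The plan of absorbing a small unmatched set into the unused part of $B$ appears in \cite{GL26}, and induction over extensions and unions was used for almost finiteness in \cite{KN21}.

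\section{\texorpdfstring{\'Etale}{Etale} groupoids, growth and Hall's condition}

Throughout, $G$ is a locally compact Hausdorff \'etale groupoid whose unit space $X$ is compact and nonempty. We do not assume that $X$ is metrizable. For $K,W\subseteq G$ we write $KW$ for the set of all defined products. Thus, for $A\subseteq X$, the sets $AK$ and $KA$ consist of the arrows of $K$ with range in $A$ and with source in $A$, respectively. For $x\in X$ the source fibre is $Gx$ and the range fibre is $xG$. If $K$ is compact, then $x\mapsto|Kx|$ is bounded and upper semicontinuous.

We say that $G$ is \emph{covered by compact open bisections} if every arrow belongs to one. In that case every compact subset of $G$ lies in a compact open set, and every compact open set is a finite disjoint union of compact open bisections. Products and inverses of compact open sets are compact open.

For $m\in\N$, the \emph{amplification} $G[m]=G\times\{1,\dots,m\}^2$ is the product of $G$ with the pair groupoid on $m$ points. The arrow $(\gamma,j,i)$ goes from $(s(\gamma),i)$ to $(r(\gamma),j)$.

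\begin{definition}\label{def:growth}
Let $H\subseteq G$ be a clopen subgroupoid containing $X$. For a compact set $K\subseteq G$ put
\[
N_H(K)=\sup_{x\in X}\bigl|\{H\gamma\mid\gamma\in Kx\}\bigr|.
\]
We say that $G$ has \emph{locally subexponential growth relative to $H$} if $N_H(K^n)^{1/n}\to1$ for every compact $K\supseteq X$. When $H=X$, so that $N_H(K)=\sup_x|Kx|$, we say that $G$ has \emph{locally subexponential growth}.
\end{definition}

The growth and covering conditions pass from $(G,H)$ to $(G[m],H[m])$. A uniformly fibrewise coarse length function in the sense of \cite{AB26} is bounded on compact sets. Hence if it has subexponential growth, and in particular if it has uniformly bounded doubling, then $G$ has locally subexponential growth. If it is comparison admissible, then $G$ is covered by compact open bisections.

Let $M(G)$ be the set of invariant regular Borel probability measures on $X$. We use the notions of comparison from \cite[Section~4]{AB26}.

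\begin{definition}\label{def:comparison}
Let $A\subseteq X$ be closed and $B\subseteq X$ open. We write $A\precsim_mB$ if there are $m+1$ finite families of open bisections whose sources together cover $A$, such that within each family the ranges are pairwise disjoint subsets of $B$. We abbreviate $\precsim_0$ to $\precsim$.

Suppose $M(G)\neq\emptyset$. Then $G$ has \emph{comparison} if $A\precsim B$ whenever $A\subseteq r(GB)$ and $\mu(A)<\mu(B)$ for all $\mu\in M(G)$. It has \emph{weak $m$-comparison} if $A\precsim_mB$ whenever $A\subseteq r(GB)$ and $\sup_\mu\mu(A)<\inf_\mu\mu(B)$.
\end{definition}

\begin{lemma}\label{lem:witness}
We have $A\precsim B$ if and only if there are finitely many compact sets $E_i\subseteq G$, each contained in an open bisection, whose sources cover $A$ and whose ranges are pairwise disjoint subsets of $B$. In that case they can be chosen so that their sources cover a neighbourhood of $A$.
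\end{lemma}

\begin{proof}
If open bisections $V_i$ implement $A\precsim B$, choose open sets $O_i$ covering $A$ with $\overline{O_i}\subseteq s(V_i)$, and put $E_i=V_i\overline{O_i}$. Conversely, suppose $E_i$ lies in the open bisection $V_i$. Choose pairwise disjoint open sets $U_i$ with $r(E_i)\subseteq U_i\subseteq B$. Then the bisections $U_iV_i$ implement $A\precsim B$.
\end{proof}

We call such a family $(E_i)$ a \emph{compact witness}.

\begin{definition}\label{def:hall}
Let $A\subseteq X$ be closed, $B\subseteq X$ open, $K\subseteq G$ compact, and $\lambda>0$. The triple $(A,B,K)$ is \emph{$\lambda$-expanding} if
\[
|BKW|\geq\lambda|W|\qquad\text{for every finite }W\subseteq AG.
\]
It is \emph{expanding} if this holds for some $\lambda>1$. We say that $G$ has the \emph{Hall property} if $A\precsim B$ for every expanding triple $(A,B,K)$ in every amplification $G[m]$.
\end{definition}

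Enlarging $K$ preserves expansion. So when $G$ is covered by compact open bisections, we may always take $K$ compact open. To pass from the Hall property to comparison we use the usual construction of invariant measures.

\begin{lemma}\label{lem:folner}
Suppose $G$ is covered by compact open bisections. Let $(F_i)$ be a net of nonempty finite subsets of $G$ with $|KF_i|/|F_i|\to1$ for every compact $K\supseteq X$. Then every weak$^*$ cluster point of the measures $\mu_i=|F_i|^{-1}\sum_{\gamma\in F_i}\delta_{r(\gamma)}$ belongs to $M(G)$.
\end{lemma}

\begin{proof}
Let $V$ be a compact open bisection, let $\theta\colon s(V)\to r(V)$ be its homeomorphism, and put $K=X\cup V\cup V^{-1}$. Left multiplication by $V$ is a bijection from $s(V)F_i$ to $r(V)F_i$ after discarding at most $|KF_i\setminus F_i|$ elements on each side. Hence
\[
\int_{r(V)}f\,d\mu_i-\int_{s(V)}f\circ\theta\,d\mu_i\longrightarrow0\qquad\text{for } f\in C(r(V)).
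\]
As $s(V)$ and $r(V)$ are clopen, every cluster point is preserved by $\theta$. A compact subset of an arbitrary open bisection is a finite disjoint union of compact subsets of compact open bisections, so invariance follows by inner regularity.
\end{proof}

We write $kA$ for the union of $k$ disjoint copies of $A$ in an amplification.

\begin{proposition}\label{prop:hall-comparison}
Suppose $G$ is covered by compact open bisections and has the Hall property.
\begin{enumerate}
\item If $A$ is closed and $B$ is open in the unit space of some $G[m]$, and $(k+1)A\precsim kB$ for some $k\in\N$, then $A\precsim B$.
\item If $A\subseteq X$ is closed, $B\subseteq X$ is open, $r(GB)=X$, and $\mu(A)<\mu(B)$ for all $\mu\in M(G)$, then $A\precsim B$.
\item If every nonempty closed invariant subset of $X$ supports a measure in $M(G)$, then $G$ has comparison.
\end{enumerate}
\end{proposition}

\begin{proof}
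(1) Replace $G$ by $G[m]$. Take a compact witness for $(k+1)A\precsim kB$, and let $K\subseteq G$ be the projection of its union. Let $W\subseteq AG$ be finite. For $\gamma\in W$ and $1\leq i\leq k+1$, choose an arrow $(\eta,j,i)$ of the witness with source $(r(\gamma),i)$. The range map is injective on the witness, so $(\gamma,i)\mapsto(\eta\gamma,j)$ is an injection into $BKW\times\{1,\dots,k\}$. Thus $(A,B,K)$ is $\frac{k+1}{k}$-expanding.

(2) By compactness there is a compact symmetric set $K_0\supseteq X$ with $BK_0x\neq\emptyset$ for all $x\in X$. With $\sigma=\sup_x|K_0x|$, we have $|F|\leq\sigma|BK_0F|$ for every finite $F\subseteq G$.

Suppose no triple $(A,B,K)$ is expanding. For each compact symmetric $K\supseteq K_0$ and each $n\in\N$, choose a finite $W\subseteq AG$ with $|BK^{n+1}W|<(1+\frac1n)|W|$. Then $|K^nW|\leq2\sigma|W|$, so for some $0\leq j<n$ the set $F=K^jW$ satisfies
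\[
|KF|\leq(2\sigma)^{1/n}|F|,\qquad |BF|\leq(1+\tfrac1n)|W|\leq(1+\tfrac1n)|AF|.
\]
These sets form a net indexed by the pairs $(K,n)$. Lemma~\ref{lem:folner} and the portmanteau theorem give $\mu\in M(G)$ with $\mu(B)\leq\mu(A)$, a contradiction.

(3) If $\mu(A)<\mu(B)$ for all $\mu\in M(G)$, then the closed invariant set $X\setminus r(GB)$ supports no such measure. It is therefore empty, and (2) applies.
\end{proof}

\section{Subexponential growth implies comparison}

In this section we prove Theorem~\ref{intro:A}. The following lemma, which needs no growth assumption, matches $A$ into $B$ apart from an exceptional set $D_0$, and leaves a set $C$ unused.

\begin{lemma}\label{lem:auction}
Suppose $G$ is covered by compact open bisections. Let $(A,B,K)$ be a $\lambda$-expanding triple with $K$ compact open, and let $L\in\N$. There are closed sets $D_0\subseteq\dots\subseteq D_L\subseteq A$ and an open set $C\subseteq B$ with the following properties.
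\begin{enumerate}
\item If $D\subseteq X$ is closed, $D_0\subseteq D$ and $D\precsim C$, then $A\cup D\precsim B$.
\item $|D_{j+1}K^{-1}KW|\geq\lambda|W|$ for $0\leq j<L$ and every finite $W\subseteq D_jG$.
\item $|AK^{-1}F|\geq|F|$ for every finite $F\subseteq(B\setminus C)G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $K=V_1\sqcup\dots\sqcup V_n$ with compact open bisections $V_i$, and put $M=nL$. For $1\leq i\leq n$, let $f_i\colon\R\to\R$ be the continuous function which, for every integer $j\equiv i\pmod n$, equals $j$ on $[j,j+n-1]$ and is affine on $[j-1,j]$. These functions are nondecreasing, and for every $t\in\R$ we have
\begin{gather}
t-n+1\leq f_i(t)\leq t\quad\text{for all }i,\label{eq:bounds}\\
f_i(t)\notin i+n\Z\quad\text{for at most one }i.\label{eq:one}
\end{gather}
Indeed, $f_i(t)\notin i+n\Z$ only if $t\in(j-1,j)$ for some $j\equiv i\pmod n$.

Given any function $p\colon A\to[0,M]$, define the \emph{bid} of an arrow $k\in V_iA$ to be
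\[
b_p(k)=f_i(p(s(k))).
\]
The \emph{rivals} of $k$ are the other arrows of $KA$ with range $r(k)$. They all lie outside $V_i$. We say that $k$ \emph{wins} for $p$ if $r(k)\in B$, $b_p(k)>\frac12$, and $b_p(k)>b_p(k')$ for every rival $k'$. Distinct winning arrows have distinct ranges. If $p$ is continuous, then so is $b_p$, and the winning arrows form a relatively open subset of $KA$, because the sets $V_iA$ are compact.

Let $\mathcal P$ be the set of continuous functions $p\colon A\to[0,M]$ such that every $x\in A$ with $p(x)<M$ is the source of a winning arrow. It contains the constant function $M$. If $p'\leq p$ and $p'(x)=p(x)$, then an arrow with source $x$ that wins for $p$ also wins for $p'$. Hence $\mathcal P$ is closed under finite minima. Put
\[
p_*=\inf_{p\in\mathcal P}p,\qquad b=b_{p_*}=\inf_{p\in\mathcal P}b_p.
\]
Both functions are upper semicontinuous. Therefore the sets
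\[
D_j=\{x\in A\mid p_*(x)\geq M-nj\},\qquad
C=B\setminus r\bigl(\{k\in KA\mid b(k)\geq\tfrac12\}\bigr)
\]
are closed and open, respectively.

We first prove (1). Choose a compact witness for $D\precsim C$ whose sources cover an open set $O\supseteq D$, and let $C_0\subseteq C$ be the union of its ranges. We have $p_*<M$ on the compact set $A\setminus O$, and $b<\frac12$ on the compact set $C_0KA$. Since $\mathcal P$ is closed under finite minima, compactness gives one $p\in\mathcal P$ with $p<M$ on $A\setminus O$ and $b_p<\frac12$ on $C_0KA$.

For each $i$, the sources of the arrows in $V_i$ that win for $p$ form a relatively open subset of $A$. These sets cover $A\setminus O$, so they contain compact sets $A_i$ which still cover $A\setminus O$. The sets $V_iA_i$ have pairwise disjoint ranges in $B\setminus C_0$. Together with the chosen witness, they form a compact witness for $A\cup D\precsim B$.

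Next we claim that no arrow wins for $p_*$. Suppose that $k\in V_i$ does, and let $x=s(k)$. Then $p_*(x)>0$ by \eqref{eq:bounds}. Choose $0<t<p_*(x)$ such that $f_i(t)>\frac12$ and $f_i(t)>b(k')$ for all rivals $k'$ of $k$. There are finitely many rivals, so some $p\in\mathcal P$ satisfies $f_i(t)>b_p(k')$ for all of them. The set
\[
Q=\{k'\in(K\setminus V_i)A\mid b_p(k')\geq f_i(t)\}
\]
is compact, and $r(k)\notin r(Q)$. Thus $U=s\bigl((B\setminus r(Q))V_i\bigr)$ is an open neighbourhood of $x$. Choose a continuous function $h\colon A\to[t,M]$ with $h(x)=t$ and $h=M$ outside $U$, and put $p'=\min(p,h)$.

Let $z\in A$ satisfy $p'(z)<M$. If $p'(z)=p(z)$, then an arrow with source $z$ wins for $p$, and hence for $p'$. Otherwise $z\in U$ and $p'(z)\geq t$. In this case the arrow in $V_iz$ has range in $B$ and bids at least $f_i(t)$, while its rivals lie outside $Q$ and bid less. So $p'\in\mathcal P$. But $p'(x)\leq t<p_*(x)$, a contradiction. This proves the claim.

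Call $k\in V_iA$ \emph{active} if $b(k)\notin i+n\Z$. By \eqref{eq:one}, each point of $A$ is the source of at most one active arrow. Let $y\in B\setminus C$, and let $\beta\geq\frac12$ be the maximum of $b$ on $yKA$. If $\beta=\frac12$, any arrow attaining it is active. If $\beta>\frac12$, then by the claim it is attained by two arrows, lying in different sets $V_i$ and $V_{i'}$. As $i+n\Z$ and $i'+n\Z$ are disjoint, one of the two is active. In both cases we can fix an active arrow $k_y\in yKA$ with $b(k_y)=\beta$. Define
\[
\iota\colon(B\setminus C)G\longrightarrow AG,\qquad\iota(\eta)=k_{r(\eta)}^{-1}\eta.
\]
This map is injective, since $k_{r(\eta)}$ is the only active arrow whose source is $r(\iota(\eta))$. This proves (3).

Finally, let $j<L$, let $W\subseteq D_jG$ be finite, and let $\eta=k\gamma\in BKW$ with $k\in K$ and $\gamma\in W$. By \eqref{eq:bounds} we have $b(k)\geq M-n(j+1)+1\geq1$, so $y=r(\eta)$ lies in $B\setminus C$. Moreover,
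\[
p_*(s(k_y))\geq b(k_y)\geq b(k)\geq M-n(j+1).
\]
Thus $\iota$ maps $BKW$ into $D_{j+1}K^{-1}KW$. Since $|BKW|\geq\lambda|W|$, this proves (2).
\end{proof}

Under subexponential growth the exceptional set is empty.

\begin{theorem}\label{thm:subexp}
Suppose $G$ is covered by compact open bisections and has locally subexponential growth. Then $G$ has the Hall property and comparison.
\end{theorem}

\begin{proof}
The hypotheses pass to amplifications, so it suffices to consider a $\lambda$-expanding triple $(A,B,K)$ in $G$ with $\lambda>1$ and $K$ compact open. Choose $L$ with $\sup_x|(K^{-1}K)^Lx|<\lambda^L$, and apply Lemma~\ref{lem:auction}. If $x\in D_0$, then $L$ applications of (2), starting from $W=\{x\}$, give $|(K^{-1}K)^Lx|\geq\lambda^L$. Hence $D_0=\emptyset$, and (1) with $D=\emptyset$ gives $A\precsim B$.

Now let $Z\subseteq X$ be closed and invariant, and let $x\in Z$. For every compact $K\supseteq X$ and $\varepsilon>0$, the growth assumption gives $j$ such that $F=K^jx$ satisfies $|KF|\leq(1+\varepsilon)|F|$. By Lemma~\ref{lem:folner}, $Z$ supports an invariant probability measure. Proposition~\ref{prop:hall-comparison}(3) gives comparison.
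\end{proof}

\begin{remark}
Theorem~\ref{thm:subexp} remains true with the growth assumption replaced by fibrewise supramenability, and so extends \cite[Theorem~A]{LMW26} beyond ample groupoids. By \cite[Section~3]{LMW26}, this property passes to amplifications and has the following uniform form. For every compact $S\supseteq X$ and $\lambda>1$ there is a compact $T\subseteq G$ such that, whenever $x\in E\subseteq Gx$, some nonempty $F\subseteq E\cap Tx$ satisfies $|SF\cap E|<\lambda|F|$.

In the proof above, take $S=X\cup K^{-1}K$ and $L>\sup_x|STx|$. If $x\in D_0$, then $D_jSTx=D_{j+1}STx$ for some $j<L$. For $E=D_jGx$ and $F$ as above we get $D_{j+1}SF\subseteq SF\cap E$, contradicting Lemma~\ref{lem:auction}(2). The invariant measures come from Lemma~\ref{lem:folner}, using $E=Gx$.
\end{remark}

The covering hypothesis is needed even under uniformly bounded doubling, and even for the weakest form of comparison.

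\begin{example}\label{ex:sharp}
For $n\geq1$ let $X_n=S^n\sqcup\RP^n$, and let $\pi\colon X_n\to\RP^n$ be the natural threefold covering. The relation $R_n=\{(x,y)\in X_n^2\mid\pi(x)=\pi(y)\}$ is a compact \'etale groupoid. Let $G$ be obtained from $\bigsqcup_nR_n$ by adding one unit, so that $X$ is the one-point compactification of $\bigsqcup_nX_n$. The function equal to $n$ on the non-units of $R_n$ and to $0$ on $X$ is a continuous proper length function. It has doubling constant $3$, since all fibres have at most three elements.

Put $A=\RP^n$ and $B=X\setminus A$. Then $A\subseteq r(GB)$, and $\mu(A)\leq\frac13<\frac23\leq\mu(B)$ for all $\mu\in M(G)$. Suppose open bisections $V_1,\dots,V_q$ implement $A\precsim_mB$. We may assume $s(V_i)\subseteq A$, so that $r(V_i)\subseteq S^n$. Each point of $A$ then lies in at most $2m+2$ of the sets $s(V_i)$.

Choose a partition of unity $(\rho_i)$ on $A$ subordinate to these sets, and vectors $e_i\in\R^{2m+2}$ such that any at most $2m+2$ of them are linearly independent. For $x\in S^n$, let $\epsilon_i(x)$ be $1$ if $x\in r(V_i)$, $-1$ if $-x\in r(V_i)$, and $0$ otherwise. Then
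\[
x\longmapsto\sum_i\epsilon_i(x)\rho_i(\pi(x))e_i
\]
is a continuous odd map $S^n\to\R^{2m+2}$ without zeros. The Borsuk--Ulam theorem gives $n\leq2m+1$. As $n$ was arbitrary, $G$ does not have weak $m$-comparison for any $m$.
\end{example}

\section{Relative growth and comparison}

In this section we prove Theorem~\ref{intro:B} and derive its applications. The exceptional set in Lemma~\ref{lem:auction} need no longer be empty. We will show that it is exponentially small compared with the unused set, and then use the subgroupoid to move one into the other. Throughout the section, $G$ is covered by compact open bisections.

Since $X$ is compact, Reiter's condition \cite[Proposition~2.2.13]{ADR00} can be normalised as follows.

\begin{definition}\label{def:amenable}
The groupoid $G$ is \emph{amenable} if for every compact $K\subseteq G$ and $\varepsilon>0$ there is $a\in C_c(G)^+$ such that
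\[
\sum_{\gamma\in xG}a(\gamma)=1\quad(x\in X),\qquad
\sum_{\gamma\in s(k)G}|a(k\gamma)-a(\gamma)|\leq\varepsilon\quad(k\in K).
\]
\end{definition}

Amenability passes to amplifications and to open subgroupoids \cite[Proposition~5.1.1]{ADR00}. Our first use of it is to turn Hall's condition into a continuous fractional matching.

Let $K\subseteq G$ be compact open and $B\subseteq X$ open. A \emph{plan on $K$ into $B$} is a continuous function $w\colon K\to[0,\infty)$ that vanishes outside $BK$ and satisfies $\sum_{k\in yK}w(k)\leq2$ for all $y\in X$. Its \emph{output} is the continuous function $x\mapsto\sum_{k\in Kx}w(k)$.

\begin{lemma}\label{lem:plan}
Let $A\subseteq X$ be closed, $B\subseteq X$ open and $K\subseteq G$ compact open.
\begin{enumerate}
\item If some plan on $K$ into $B$ has output at least $\alpha>0$ on $A$, then $(A,B,K)$ is $\frac\alpha2$-expanding.
\item If $G$ is amenable and $(A,B,K)$ is $N$-expanding with $N\in\N$, then some plan on $K$ into $B$ has output $N$ on $A$.
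\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $W\subseteq AG$ be finite. The sum of $w(k)$ over all composable pairs $(k,\gamma)\in K\times W$ is at least $\alpha|W|$. Grouping the pairs by their product shows that it is at most $2|BKW|$.

(2) Write $K=V_1\sqcup\dots\sqcup V_n$ with compact open bisections $V_i$. Take $a$ as in Definition~\ref{def:amenable} with $\varepsilon=1/n$, and let $T=\bigsqcup_tU_t$ be a finite disjoint union of compact open bisections containing its support.

Fix $z\in X$. By Hall's theorem for finite graphs, we can assign to each $\gamma\in ATz$ exactly $N$ arrows $k\in BKr(\gamma)$ so that all the products $k\gamma$ are distinct. Let $I_z$ be the set of index pairs $(i,t)$ such that an arrow of $V_i$ is assigned to an arrow of $U_t$. There is an open neighbourhood $O_z$ of $z$ such that for all $z'\in O_z$:
\begin{itemize}
\item for $(i,t)\in I_z$, the set $V_iU_tz'$ consists of one arrow, whose range is in $B$;
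\item these arrows are distinct for distinct pairs in $I_z$;
\item if $AU_tz'\neq\emptyset$, then $AU_tz\neq\emptyset$.
\end{itemize}
The last two conditions hold near $z$ because the sets $V_iU_t\cap V_{i'}U_{t'}$ and $AU_t$ are compact.

Choose a finite partition of unity $(\rho_j)$ on $X$, with $\rho_j$ supported in some $O_{z_j}$. For composable $k\in V_i$ and $\gamma\in U_t$ put
\[
u(k,\gamma)=\sum_{j:\,(i,t)\in I_{z_j}}\rho_j(s(\gamma)).
\]
Then $0\leq u\leq1$, and $u(k,\gamma)=0$ unless $r(k)\in B$. Moreover,
\[
\sum_{k\in Kr(\gamma)}u(k,\gamma)=N\quad(\gamma\in AT),\qquad
\sum_{k\gamma=\eta}u(k,\gamma)\leq1\quad(\eta\in G).
\]
Define $w(k)=\sum_{\gamma\in s(k)T}u(k,\gamma)a(\gamma)$. This function is continuous, vanishes outside $BK$, and has output $N$ on $A$. For $y\in X$ we have $|yK|\leq n$, and therefore
\[
\sum_{k\in yK}w(k)\leq n\varepsilon+\sum_{k\in yK}\sum_{\gamma\in s(k)T}u(k,\gamma)a(k\gamma)
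\leq1+\sum_{\eta\in yG}a(\eta)=2.\qedhere
\]
\end{proof}

Given a triple $(A,B,K)$, call a finite set $F\subseteq BG$ \emph{spare} if $|AK^{-1}F|<|F|$. This notion is invariant under right translation between source fibres. By Lemma~\ref{lem:auction}(3), every spare set meets $CG$. Our second use of amenability is to find spare sets of bounded size. The argument is the standard one by which property A gives uniform local amenability, cf.\ \cite{BNSWW13}.

\begin{lemma}\label{lem:local}
Suppose $G$ is amenable. Let $(A,B,K)$ be a triple with $K$ compact open, and let $0<\kappa<1$. There are a compact open set $T\subseteq G$ and an open set $Y\subseteq X$ such that:
\begin{enumerate}
\item $Ty$ contains a spare set for every $y\in Y$;
\item $|AK^{-1}F|\geq\kappa|F|$ for every finite $F\subseteq BG$ with $YT^{-1}F=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\sup_x|Kx|$. Take $a$ as in Definition~\ref{def:amenable} with $(1+n\varepsilon)\kappa\leq1$, and let $T$ be a compact open set containing its support. Let $Y$ be the set of all $y$ such that $Ty$ contains a spare set.

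If $F\subseteq Ty$ is spare, then $F=T'y$ for some compact open $T'\subseteq T$. For $y'$ near $y$, the set $T'y'$ lies in $BG$ and has $|F|$ elements. Also $|AK^{-1}T'y'|\leq|AK^{-1}T'y|$ for $y'$ near $y$, because $AK^{-1}T'$ is compact. So $Y$ is open.

Suppose $F\subseteq BG$ is finite and $|AK^{-1}F|<\kappa|F|$. Passing to a subset, we may assume $F\subseteq Gx$ for some $x$. For $\xi\in Gx$ and $t>0$ put
\[
F_{\xi,t}=\{\eta\in F\mid a(\eta\xi^{-1})>t\}\subseteq T\xi.
\]
Since $\xi\mapsto\eta\xi^{-1}$ is a bijection $Gx\to r(\eta)G$, we have $\sum_\xi\int_0^\infty|F_{\xi,t}|\,dt=|F|$. On the other hand,
\begin{align*}
\sum_\xi\int_0^\infty|AK^{-1}F_{\xi,t}|\,dt
&\leq\sum_{\gamma\in AK^{-1}F}\sum_\xi\max_{k\in Kr(\gamma)}a(k\gamma\xi^{-1})\\
&\leq(1+n\varepsilon)|AK^{-1}F|<|F|.
\end{align*}
Hence some $F_{\xi,t}$ is spare, and in particular nonempty. Then $r(\xi)\in Y$ and $\xi\in T^{-1}F$, which proves (2).
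\end{proof}

The next proposition is the main step. It reduces the Hall property to triples with exponentially large ratio.

\begin{proposition}\label{prop:absorb}
Suppose $G$ is amenable. Assume that for every compact open $S\supseteq X$ and every $\rho>1$, the following holds for all sufficiently large $L$:
\begin{equation}\label{eq:absorb}
(D,C,S^L)\text{ is $\rho^L$-expanding}\quad\Longrightarrow\quad D\precsim C.
\end{equation}
Then $A\precsim B$ for every expanding triple $(A,B,K)$ in $G$.
\end{proposition}

\begin{proof}
Let $(A,B,K)$ be $\lambda$-expanding, with $\lambda>1$ and $K$ compact open. Choose $\kappa\in(\frac12,1)$ with $\tau:=\kappa\lambda>1$, and take $T$ and $Y$ from Lemma~\ref{lem:local}. Let $S$ be a symmetric compact open set containing $X$, $K$, $K^{-1}K$, $KK^{-1}$ and $T$. Put $\sigma=\sup_x|Sx|$, and choose $q\in\N$ with $\tau^q\geq\sigma^3$. None of these choices depends on the integer $L\geq1$, which we will take large at the end. Put $N=\lfloor\tau^L\rfloor$.

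We first set aside the part of $A$ that is far from $Y$. Consider the closed set
\[
Z=A\setminus r(S^{L+1}Y).
\]
For a finite $W\subseteq ZG$, put $F_0=BKW$ and $F_{j+1}=BKAK^{-1}F_j$, so that $F_j\subseteq S^{j+1}W$. For $j<L$ we have $YT^{-1}F_j\subseteq YS^{L+1}W=\emptyset$. Lemma~\ref{lem:local}(2) and expansion give $|F_{j+1}|\geq\tau|F_j|$. Thus $(Z,B,S^{L+1})$ is $N$-expanding.

By Lemma~\ref{lem:plan}(2), some plan on $S^{L+1}$ into $B$ has output $N$ on $Z$. Let $Z'$ be the closed neighbourhood of $Z$ on which its output is at least $N/2$. Then $(Z',B,S^{L+1})$ is $\frac N4$-expanding by Lemma~\ref{lem:plan}(1). The closed set $A'=A\setminus\operatorname{int}Z'$ is contained in $r(S^{L+1}Y)$.

Apply Lemma~\ref{lem:auction} to $(A',B,K)$ and $L$, obtaining $D_0$ and $C$. By part (2) of that lemma and one more use of expansion, $(D_0,B,S^{L+1})$ is $N$-expanding. Put $D=D_0\cup Z'$. At least half of any finite subset of $DG$ lies in $D_0G$ or in $Z'G$, so
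\begin{equation}\label{eq:small}
(D,B,S^{L+1})\text{ is $\tfrac N8$-expanding.}
\end{equation}

We claim that the unused set is large, in the sense that
\begin{equation}\label{eq:large}
|CS^{(q+4)L}F|\geq(1-\kappa)|F|\qquad\text{for every finite }F\subseteq BG.
\end{equation}
To see this, now put $F_0=F$, $W_j=A'K^{-1}F_j$ and $F_{j+1}=BKW_j$. Then $F_j\subseteq S^jF$ and $W_j\subseteq S^{j+1}F$. Whenever $|CF_j|<(1-\kappa)|F_j|$, Lemma~\ref{lem:auction}(3) gives $|W_j|\geq\kappa|F_j|$, and hence $|F_{j+1}|\geq\tau|F_j|$.

Suppose $|CF_j|\geq(1-\kappa)|F_j|$ for some $j\leq qL$. For the first such $j$ we have $|F_j|\geq|F|$, and \eqref{eq:large} follows. If there is no such $j$, then
\[
|W_{qL}|\geq\kappa\tau^{qL}|F|\geq\kappa\sigma^{L+2}|F|.
\]
Each $\gamma\in W_{qL}$ has range in $r(S^{L+1}Y)$, so $S^{L+2}\gamma$ contains a spare set for $(A,B,K)$. This set is also spare for $(A',B,K)$, and so it meets $CG$. Any given arrow lies in $S^{L+2}\gamma$ for at most $\sigma^{L+2}$ arrows $\gamma$. Therefore
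\[
|CS^{L+2}W_{qL}|\geq\kappa|F|\geq(1-\kappa)|F|.
\]
Since $S^{L+2}W_{qL}\subseteq S^{(q+4)L}F$, this proves \eqref{eq:large}.

By \eqref{eq:small} and \eqref{eq:large}, the triple $(D,C,S^{(q+6)L})$ is $\frac{(1-\kappa)N}{8}$-expanding. For large $L$ this ratio exceeds $\tau^{L/2}$. The hypothesis, applied to $S^{q+6}$ and $\rho=\sqrt\tau$, then gives $D\precsim C$ once $L$ is large enough. Lemma~\ref{lem:auction}(1) yields $A'\cup D\precsim B$, and $A\subseteq A'\cup D$.
\end{proof}

To verify \eqref{eq:absorb}, we let each point of $D$ choose a coset along which it sends a large amount of mass. A point may choose several cosets, so no partition of $D$ is needed.

\begin{lemma}\label{lem:cosets}
Suppose $G$ is amenable, and let $H\supseteq X$ be a clopen subgroupoid with the Hall property. If $K\supseteq X$ is compact open and $(D,C,K)$ is $4N_H(K)$-expanding, then $D\precsim C$.
\end{lemma}

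\begin{proof}
Put $N=N_H(K)$, and write $K=V_1\sqcup\dots\sqcup V_n$ with compact open bisections $V_i$. The set $HV$ is clopen for every compact open bisection $V$. Hence
\[
U_i=V_i\setminus H(V_1\cup\dots\cup V_{i-1}),\qquad K_i=K\cap HU_i
\]
are compact open. Each coset $H\gamma$ that meets $K$ contains exactly one arrow of $\bigsqcup_iU_i$. So the sets $K_i$ partition $K$, and for each $x$ at most $N$ of the sets $K_ix$ are nonempty.

By Lemma~\ref{lem:plan}(2) there is a plan $w$ on $K$ into $C$ with output $4N$ on $D$. The closed sets
\[
D_i=\Bigl\{x\in D\Bigm|\sum_{k\in K_ix}w(k)\geq4\Bigr\}\subseteq s(U_i)
\]
therefore cover $D$. In $H[n]$ consider
\[
D'=\bigcup_ir(U_iD_i)\times\{i\},\qquad C'=C\times\{1\},\qquad
K'=\bigcup_iK_iU_i^{-1}\times\{(1,i)\}.
\]
Send $k\in K_i$ to $(ku^{-1},1,i)$, where $u\in U_i$ has the same source as $k$. This is a homeomorphism $K\to K'$, and it carries $w$ to a plan on $K'$ into $C'$ with output at least $4$ on $D'$. By Lemma~\ref{lem:plan}(1), the triple $(D',C',K')$ is $2$-expanding in $H[n]$. Hence $D'\precsim C'$.

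In other words, there are finitely many open bisections $O_{ij}\subseteq H$, with pairwise disjoint ranges in $C$, such that $r(U_iD_i)\subseteq\bigcup_js(O_{ij})$ for each $i$. The bisections $O_{ij}U_i$ implement $D\precsim C$.
\end{proof}

\begin{theorem}\label{thm:relative}
Suppose $G$ is amenable and covered by compact open bisections. Let $H\supseteq X$ be a clopen subgroupoid relative to which $G$ has locally subexponential growth. If $H$ has the Hall property, then so does $G$.
\end{theorem}

\begin{proof}
Let $S\supseteq X$ be compact open and $\rho>1$. For large $L$ we have $\rho^L\geq4N_H(S^L)$, so \eqref{eq:absorb} holds by Lemma~\ref{lem:cosets}. Proposition~\ref{prop:absorb} gives $A\precsim B$ for all expanding triples in $G$. The same argument applies to each pair $H[m]\subseteq G[m]$.
\end{proof}

Theorem~\ref{thm:relative} can be iterated. The treatment of subgroups and quotients below goes back to Chou \cite{Cho80}.

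\begin{corollary}\label{cor:cocycle}
Suppose $G$ is amenable and covered by compact open bisections. Let $c\colon G\to\Gamma$ be a continuous homomorphism to a discrete subexponentially amenable group. If $c^{-1}(e)$ has the Hall property, then so does $G$.
\end{corollary}

\begin{proof}
Let $\mathcal C$ be the class of groups $\Gamma$ for which the assertion holds for all $G$ and $c$. For each subgroup $\Lambda\leq\Gamma$, the subgroupoid $c^{-1}(\Lambda)$ is clopen, contains $X$, is amenable, and is covered by compact open bisections.

For $H=c^{-1}(e)$ we have $N_H(K^n)\leq|c(K)^n|$. So by Theorem~\ref{thm:relative}, $\mathcal C$ contains every group whose finitely generated subgroups have subexponential growth. If $\Lambda\leq\Gamma$ is normal and $\Lambda,\Gamma/\Lambda\in\mathcal C$, then the Hall property passes from $H$ to $c^{-1}(\Lambda)$, and from there to $G$. Thus $\mathcal C$ is closed under extensions. If $\Gamma$ is a directed union of subgroups $\Lambda_i\in\mathcal C$, then every compact subset of $G[m]$ lies in some $c^{-1}(\Lambda_i)[m]$, where an expanding triple remains expanding. Thus $\mathcal C$ is closed under directed unions.

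Now consider the groups all of whose subquotients belong to $\mathcal C$. A subquotient of an extension is an extension of subquotients, and likewise for directed unions. So these groups form a class closed under all four operations. It contains the finitely generated groups of subexponential growth, and hence every subexponentially amenable group.
\end{proof}

\subsection{Global and partial actions}

A partial action $\theta$ of a discrete group $\Gamma$ on $X$ consists of homeomorphisms $\theta_g\colon X_{g^{-1}}\to X_g$ between open sets, with $\theta_e=\operatorname{id}_X$ and with $\theta_{gh}$ extending $\theta_g\theta_h$. Its groupoid is
\[
X\rtimes_\theta\Gamma=\{(\theta_g(x),g,x)\mid g\in\Gamma,\ x\in X_{g^{-1}}\}.
\]
The application to partial actions in \cite[Section~4.1]{AB26} concerns $\Gamma=\Z^d$, and assumes semi-saturation in order to obtain doubling. Neither restriction is needed here.

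\begin{corollary}\label{cor:actions}
Let $\theta$ be a partial action with clopen domains of a subexponentially amenable group $\Gamma$ on a compact Hausdorff space $X$. Then $X\rtimes_\theta\Gamma$ has the Hall property. It has comparison if $\theta$ is a global action, or if $\theta$ is minimal and has an invariant probability measure.
\end{corollary}

\begin{proof}
Let $c(y,g,x)=g$. The sets $c^{-1}(g)$ are compact open bisections covering the groupoid. Since the domains are clopen, the graph of $\theta$ is closed, so its enveloping action is on a locally compact Hausdorff space \cite[Section~1]{Aba03}. Thus $X\rtimes_\theta\Gamma$ is an open subgroupoid of a transformation groupoid of the amenable group $\Gamma$, and is amenable. The groupoid $c^{-1}(e)=X$ has the Hall property by Theorem~\ref{thm:subexp}, so Corollary~\ref{cor:cocycle} applies.

In both of the stated cases, every nonempty closed invariant set supports an invariant probability measure. Proposition~\ref{prop:hall-comparison}(3) gives comparison.
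\end{proof}

\begin{corollary}\label{cor:af}
A free action of a countably infinite subexponentially amenable group $\Gamma$ on a compact metrizable space $X$ is almost finite if and only if it has the small boundary property. If it has this property and is minimal, then $C(X)\rtimes\Gamma$ is $\mathcal Z$-stable.
\end{corollary}

\begin{proof}
By \cite[Theorem~6.1]{KS20}, a free action of a countably infinite amenable group on a compact metrizable space is almost finite exactly when it has comparison and the small boundary property. Comparison is formulated there for pairs of open sets, and follows by applying Corollary~\ref{cor:actions} to the closed subsets of the first set. Free minimal almost finite actions have $\mathcal Z$-stable crossed products by \cite[Theorem~12.4]{Ker20}.
\end{proof}

\subsection{Ample groupoids}

Let $G$ be ample. Its type semigroup $S(G)$ consists of the compact open subsets of the unit spaces of the $G[m]$, where the source and range of each compact open bisection are identified \cite{BL20}. Addition is disjoint union, and $[A]\leq[B]$ is equivalent to $A\precsim B$. The semigroup is \emph{almost unperforated} if $(k+1)a\leq kb$ implies $a\leq b$ for every $k\in\N$.

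We use the following result of Liu, Ma and Wu \cite[Theorem~B]{LMW26}, proved for actions of amenable groups by Glasner and Liu \cite{GL26}. If $G$ is amenable and ample with compact unit space, then
\begin{equation}\label{eq:three-two}
3a\leq2b\quad\Longrightarrow\quad a\leq b\qquad(a,b\in S(G)).
\end{equation}
We also need an elementary fact about graphs of degree two.

\begin{lemma}\label{lem:halving}
Let $G$ be ample, let $a,b\in S(G)$ satisfy $2a\leq2b$, and let $N\in\N$. There is $d\in S(G)$ with $a\leq b+d$ and $Nd\leq2a$.
\end{lemma}

\begin{proof}
Let $a=[A]$ and $b=[B]$. Regard the arrows of a compact open bisection from $2A$ into $2B$ as the edges of a bipartite multigraph on $A\sqcup B$. Vertices of $A$ have degree two, and vertices of $B$ have degree at most two. The edges split into four clopen matchings, according to the copies of $A$ and $B$ that they join. Going through these in turn, and adding the edges whose ends are both still free, we obtain a clopen maximal matching. Let $x$ be the class of the matched part of $A$.

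Suppose an edge outside the matching ends at a matched vertex of $B$. Let $\pi$ send it to the non-matching edge at the partner of that vertex. The partial map $\pi$ is injective and is locally implemented by bisections. By maximality, the edges at unmatched vertices of $A$ lie in its domain. They do not lie in its image, so their forward orbits are disjoint and have no repetitions.

Let $e$ be the class of the set of unmatched vertices of $A$ having an edge on which $\pi^N$ is defined. Let $a'$ be the class of the remaining unmatched vertices of $A$, and $b'$ the class of the unmatched part of $B$. Following the orbits for $N$ steps, for one step, and to their ends, respectively, gives the three inequalities in
\[
a=x+e+a',\quad b=x+b',\quad Ne\leq x,\quad2a'\leq x,\quad2a'\leq2b'.
\]
In particular $3a'\leq a$. Repeat the construction with $a'$ and $b'$, for a total of $t$ rounds, where $3^t\geq N$. We obtain $a=\sum_ix_i+\sum_ie_i+a_t$ with $\sum_ix_i\leq b$, $N\sum_ie_i\leq\sum_ix_i\leq a$ and $Na_t\leq a$. Put $d=\sum_ie_i+a_t$.
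\end{proof}

\begin{theorem}\label{thm:ample}
Every amenable Hausdorff ample groupoid $G$ with compact unit space has the Hall property. In particular, $S(G)$ is almost unperforated.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{eq:dyadic}
2^ja\leq2^jb\quad\Longrightarrow\quad a\leq2b\qquad(a,b\in S(G),\ j\in\N).
\end{equation}
Put $N=9^j$. Successive applications of Lemma~\ref{lem:halving} give $d_1,\dots,d_j$ with
\[
2^{j-i}a\leq2^{j-i}b+d_1+\dots+d_i,\qquad Nd_i\leq2^ja\leq2^jb.
\]
For $d=d_1+\dots+d_j$ we have $a\leq b+d$ and $3^{2j}d\leq j2^jb\leq2^{2j}b$. Applying \eqref{eq:three-two} $2j$ times gives $d\leq b$, which proves \eqref{eq:dyadic}.

Now let $(D,C,K)$ be $7$-expanding, with $K$ compact open. Lemma~\ref{lem:plan}(2) gives a plan with output $7$ on $D$. Approximating it from below, we get a locally constant plan $w$ on $K$ into $C$, with values in $2^{-j}\Z$ for some $j$, whose output is at least $6$ on a clopen set $D'\supseteq D$. The set $C'=r(\{w>0\})$ is a clopen subset of $C$. Writing $2^jw$ as a sum of indicator functions of compact open bisections gives
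\[
6\cdot2^j[D']\leq2\cdot2^j[C'].
\]
Hence $3[D']\leq2[C']$ by \eqref{eq:dyadic}, and $[D']\leq[C']$ by \eqref{eq:three-two}. Thus $D\precsim C$.

This verifies the hypothesis of Proposition~\ref{prop:absorb} for $G$, and in the same way for every $G[m]$. So $G$ has the Hall property, and almost unperforation follows from Proposition~\ref{prop:hall-comparison}(1).
\end{proof}

\begin{thebibliography}{BNSWW13}

\bibitem[Aba03]{Aba03} F.~Abadie, \emph{Enveloping actions and Takai duality for partial actions}, J. Funct. Anal. 197 (2003), 14--67.

\bibitem[ADR00]{ADR00} C.~Anantharaman-Delaroche and J.~Renault, \emph{Amenable groupoids}, Monographies de L'Enseignement Math\'ematique 36, Geneva, 2000.

\bibitem[AB26]{AB26} A.~Austad and C.~B\"onicke, \emph{Growth conditions for \'etale groupoids: amenability and comparison}, arXiv:2605.16013.

\bibitem[BL20]{BL20} C.~B\"onicke and K.~Li, \emph{Ideal structure and pure infiniteness of ample groupoid $C^*$-algebras}, Ergodic Theory Dynam. Systems 40 (2020), 34--63.

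\bibitem[BNSWW13]{BNSWW13} J.~Brodzki, G.~A. Niblo, J.~\v{S}pakula, R.~Willett and N.~Wright, \emph{Uniform local amenability}, J. Noncommut. Geom. 7 (2013), 583--603.

\bibitem[Cho80]{Cho80} C.~Chou, \emph{Elementary amenable groups}, Illinois J. Math. 24 (1980), 396--407.

\bibitem[DGS86]{DGS86} G.~Demange, D.~Gale and M.~Sotomayor, \emph{Multi-item auctions}, J. Political Economy 94 (1986), 863--872.

\bibitem[DZ23]{DZ23} T.~Downarowicz and G.~Zhang, \emph{Symbolic extensions of amenable group actions and the comparison property}, Mem. Amer. Math. Soc. 281 (2023), no.~1390.

\bibitem[ET26]{ET26} G.~Elek and \'A.~Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem[Gar26]{Gar26} E.~Gardella, \emph{Classifiability of crossed products}, arXiv:2610.06586.

\bibitem[GL26]{GL26} E.~Glasner and C.~Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

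\bibitem[Gri84]{Gri84} R.~I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 939--985.

\bibitem[Gro81]{Gro81} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--78.

\bibitem[Ker20]{Ker20} D.~Kerr, \emph{Dimension, comparison, and almost finiteness}, J. Eur. Math. Soc. 22 (2020), 3697--3745.

\bibitem[KN21]{KN21} D.~Kerr and P.~Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.

\bibitem[KS20]{KS20} D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. 374 (2020), 1--31.

\bibitem[KM26]{KM26} D.~Keuppens and D.~Mart\'inez, \emph{A groupoid model for R{\o}rdam's finite-infinite $C^*$-algebra}, arXiv:2610.01543.

\bibitem[LMW26]{LMW26} C.~Liu, X.~Ma and J.~Wu, \emph{Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability}, arXiv:2610.08511.

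\bibitem[LN11]{LN11} R.~Lyons and F.~Nazarov, \emph{Perfect matchings as IID factors on non-amenable groups}, European J. Combin. 32 (2011), 1115--1125.

\bibitem[Nar22]{Nar22} P.~Naryshkin, \emph{Polynomial growth, comparison, and the small boundary property}, Adv. Math. 406 (2022), 108519.

\bibitem[Nar24]{Nar24} P.~Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, preprint, 2024.

\bibitem[STW25]{STW25} C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Nuclear $C^*$-algebras: 99 problems}, preprint, 2025.

\end{thebibliography}

\end{document}
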